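\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Gv}{\mathrm{G}^{\vee}}
\newcommand{\Gt}{\widetilde{\mathrm{G}}}
\newcommand{\fgv}{\mathfrak{g}^{\vee}}
\newcommand{\fgt}{\widetilde{\mathfrak{g}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
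\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title[]{ARTHUR'S MULTIPLICITY FORMULA FOR UNIPOTENT PACKETS OVER $\Fq(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

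\maketitle

\begin{abstract}
Let $\G$ be a split adjoint group over $\Fq(t)$, and let $\psi$ be an everywhere unramified discrete Arthur parameter. The local packets of $\psi$ are Aubert--Zelevinsky duals of tempered unipotent $L$-packets. We prove Arthur's multiplicity formula for all representations with Iwahori-fixed vectors in the near equivalence class of $\psi$. The type of $\G$, the prime power $q$ and the number of ramified places are arbitrary, and the formula counts cusp forms as well as residues. The proof identifies automorphic functions with twisted traces on tensor powers of the noncommutative Grothendieck resolution. For the orbit $F_4(a_3)$, the multiplicities are dimensions of spaces of $S_4$-invariants.
\end{abstract}

\section{Introduction}

Let $F=\Fq(t)$, with ring of adeles $\mathbb A$. A place $v$ of $F$ has degree $d_v$, and we put $q_v=q^{d_v}$. Let $\G$ be a split semisimple group of adjoint type, with complex dual group $\Gv$ and dual Lie algebra $\fgv$. For an irreducible admissible representation $\pi=\otimes\pi_v$ of $\G(\mathbb A)$, let $m(\pi)$ be its multiplicity in the discrete spectrum of $L^2(\G(F)\backslash\G(\mathbb A))$.
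\vskip .1in

An Arthur parameter $\psi:W_F\times\mathrm{SL}(2)\to\Gv$ that is unramified at every place amounts to an $\mathfrak{sl}_2$-triple $\{e,h,f\}$ in $\fgv$ and a compact element $s_0$ centralizing it. We assume that $\psi$ is {\it discrete}, that is, its centralizer $A_\psi$ is finite. Put
\[ s=s_0\,q^{h/2},\qquad s_v=s^{d_v}.\]
The group $A_\psi$ maps to the component group $A_{\psi_v}$ of the centralizer of $(s_v,e)$. Let $\cB_e^{s_v}$ be the variety of $s_v$-stable Borel subalgebras containing $e$. To each irreducible representation $\rho$ of $A_{\psi_v}$ occurring in $H_*(\cB_e^{s_v})$, Kazhdan and Lusztig \cite{kl} attach a tempered representation $X(s_v,e,\rho)$ of $\G(F_v)$. The Aubert--Zelevinsky duals
\[\pi_v(\rho)=AZ\big(X(s_v,e,\rho)\big)\]
are the Iwahori-spherical members of the Arthur packet of $\psi_v$. For $s_0=1$ this packet is the {\it basic Arthur packet} of \cite{cmbo}.
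\vskip .1in

Much is now known about these packets locally. Barchini and L\H{o}rincz \cite{bl} recovered the basic packet of $F_4(a_3)$ from characteristic cycles. Antor and Okada \cite{ao} described $AZ$ microlocally, and Ciubotaru and Okada \cite{co} computed the microlocal packets of exceptional groups at real infinitesimal character. Arthur \cite{art} introduced the packets for a global purpose: they should describe the discrete spectrum. Our main result says that they do.

\begin{theorem}\label{main}
Let $\pi$ be an irreducible admissible representation of $\G(\mathbb A)$ all of whose local components have Iwahori-fixed vectors.
\begin{enumerate}
\item Let $\psi$ be as above, and suppose that $\pi_v$ has Satake parameter $s_v$ for almost all $v$. Then $m(\pi)=0$ unless every $\pi_v$ has the form $\pi_v(\rho_v)$. In that case
\[ m(\pi)=\dim\Big(\bigotimes_v\rho_v\Big)^{A_\psi}.\]
\item Suppose that $\pi$ is cuspidal and that, for some semisimple $s\in\Gv$, almost every $\pi_v$ has Satake parameter $s^{d_v}$. Then $s$ comes from a discrete $\psi$, so that {\rm (1)} applies.
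\end{enumerate}
\end{theorem}

This is the formula predicted in \cite{art}. Arthur's sign character is trivial here, because $W_F$ acts on $\fgv$ by a sum of characters. The multiplicities are unbounded for $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$, where $A_\psi$ is $S_3$, $S_4$ and $S_5$ when $s_0=1$.
\vskip .1in

Over number fields, the analogue for $G_2(a_1)$ is due to Gan, Gurevich and Jiang \cite{ggj} and Gan \cite{gan}. For a general split group, the spherical Eisenstein spectrum was determined in \cite{ko} and \cite{dho}. Non-spherical residues are studied in \cite{mo} for classical groups and in \cite{ha} for $F_4$. Over function fields, \cite{glr} studies the Arthur $\mathrm{SL}(2)$ at level one, and \cite{oa} attaches Arthur parameters to cusp forms of any level, but not packets or multiplicities. The result closest to ours is that of Prasad \cite{pr}, who treats $\Fq(t)$ with Iwahori level at two rational places. There the space of automorphic functions is a copy of the affine Hecke algebra. With three or more places this description is lost, and cusp forms appear.
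\vskip .1in

The main new step is Theorem \ref{descent}, which holds on any curve. It recovers the relevant functions of Iwahori level from their cycle classes on {\it unramified} stacks of shtukas. On $\PP^1$ the cohomology of those stacks can be computed, and automorphic functions turn into twisted traces on an explicit algebra (Theorem \ref{traces}). We borrow several ideas. Excursion operators are due to V.~Lafforgue \cite{laf}, and their relation with cycle classes to Xiao and Zhu \cite{xz}. Salmon \cite{sal} relates monodromy on shtukas to two-sided cells. The shape of Theorem \ref{traces} is suggested by the conjectures of \cite{zhu} and by the Hochschild homology computations of \cite{bchn} and \cite{propp}.
\vskip .1in

Theorem \ref{main} does not cover the packet members without Iwahori-fixed vectors, nor curves of positive genus. The genus enters the proof through Proposition \ref{sph}.
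\vskip .1in

The paper is organized as follows. Section 2 states the results that we quote and proves two lemmas. Section 3 contains the descent theorem. Theorem \ref{main} is proved in Section 4 and made explicit for $F_4(a_3)$ in Section 5. The computation with unramified shtukas is deferred to the Appendix.

\section{Preliminaries}

We identify $\overline{\mathbb Q}_\ell$ with $\C$, and $\fgv$ with its dual. The group $\Gt=\Gv\times\C^\times$ acts on $\fgv$ by $(g,z)\xi=z^{-2}\Ad(g)\xi$. It also acts on the Grothendieck resolution $\fgt\to\fgv$, whose fibre over $e$ is $\cB_e$. For a triple $\{e,h,f\}$, we write $Z_e$ for its centralizer in $\Gv$ and $Z_e^c$ for a maximal compact subgroup of $Z_e$.

\subsection{Standard modules}\label{std}
Let $\cH_v$ be the Iwahori--Hecke algebra of $\G(F_v)$. We identify Iwahori-spherical representations with $\cH_v$-modules. Let $a=(g,q_v^{1/2})\in\Gt$ be semisimple and fix $e$, and let $D$ be the Zariski closure of $\langle a\rangle$. The standard module is
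\[K(a,e)=K^D(\cB_e)\otimes_{R(D)}\C_a .\]
It is isomorphic to $H_*(\cB_e^g)$, by localization and \cite{dlp}. We let $\cH_v$ act on it as in \cite{kl}, but twisted by the involution that induces $AZ$. We use the following facts from \cite[Theorems 7.12, 8.2, 8.3]{kl} and \cite{bamo}.
\begin{enumerate}
\item[(K1)] Each simple quotient of $K(a,e)$ has the form $AZ(X(g,e,\rho))$. Its isomorphism class determines $(g,e,\rho)$ up to conjugacy.
\item[(K2)] If $g\in q_v^{h/2}Z_e^c$, then $K(a,e)=\bigoplus_\rho\rho\otimes AZ(X(g,e,\rho))$, and the summand with $\rho$ trivial is spherical. If moreover the centralizer of $(g,e)$ is finite, then each $X(g,e,\rho)$ is square integrable.
\end{enumerate}

\begin{remark}
The customary normalizations (left or right actions, arithmetic or geometric Frobenius) differ by passing to contragredients or by dualizing $\rho$. Such a change, made at all places, does not affect Theorem \ref{main}. We normalize the Satake isomorphism to agree with {\rm (K2)}.
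\end{remark}

\subsection{Hecke categories}\label{hc}
Let $I\subset L^+\G\subset L\G$ be the Iwahori group, the arc group and the loop group over $\overline{\mathbb F}_q$. Call an equivariant complex on a partial affine flag variety {\it even} if it is a direct sum of complexes $IC[2n](n)$, where $IC$ is normalized to be constant, in degree zero, on its open orbit. Even complexes are pure of weight zero. They are stable under convolution, and Frobenius fixes all morphisms between them \cite[Section 3]{by}. An even complex $K$ has an even dual $K^\vee$, with unit and counit
\[\eta:\one\to K*K^\vee,\qquad K^\vee*K\to\one .\]
Let $\mathsf S$ and $\mathsf P$ be the categories of even complexes on $L^+\G\backslash L\G/L^+\G$ and $I\backslash L\G/L^+\G$. By a {\it generator} we mean the constant sheaf $B$ on $\overline{IwI}/I$, where $w$ is a simple affine reflection or has length zero.

\begin{theorem}\cite{abg,bf,mr,bm}\label{coh}
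\begin{enumerate}
\item Geometric Satake extends to a monoidal equivalence between $\mathsf S$ and the category of $\Gt$-equivariant modules $V\otimes\C[\fgv]$, where $V$ is a finite-dimensional representation of $\Gt$ trivial on $(2\rho(-1),-1)$. Here $2\rho$ is the sum of the positive coroots of $\Gv$.
\item There is a fully faithful functor of $\mathsf S$-module categories $K\mapsto\cE_K$ from $\mathsf P$ to $\Gt$-equivariant vector bundles on $\fgt$. It carries convolution with a generator $B$, as a module functor, to the corresponding reflection functor or length zero braid functor $\Xi_B$.
\item We have $\Ext^{>0}_{\fgt}(\cE_K,\cE_{K'})=0$ for all $K,K'$, and some $\cE_K$ generates $D^b\mathrm{Coh}(\fgt)$.
\end{enumerate}
\end{theorem}

We recall where the compatibilities in (2) come from. Equivariant cohomology on one side, and restriction to the Kostant slice on the other, are fully faithful functors into the same category of modules. Both turn the left and right actions into tensor products, and $\cE_K$ is defined by matching the images \cite{bf,mr}. On $K$-theory the functors $\Xi_B$ induce the action of Subsection \ref{std}, a reflection functor giving a nonzero multiple of $T_w+1$; see \cite{ri} and \cite[Section 1.3]{bm}.
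\vskip .1in

For $K\in\mathsf P$ let $\sA=\End_{\fgt}(\cE_K)$, a $\Gt$-equivariant algebra over $\C[\fgv]$. For $\cF\in\mathsf S$ we have
\[\Hom(K^\vee*K,\cF)=\Hom(K,K*\cF)=(\sA\otimes_{\C[\fgv]}\cF)^{\Gt}.\]
So $\sA$ is free of finite rank over $\C[\fgv]$, and the coalgebra $K^\vee*K$ is its dual $\sA^*$. If $\cE_K$ generates, then by (3) every $\Hom(\cE_K,\cE_{K'})$ is a projective $\sA$-module. Adding a summand to $K$ then replaces $\sA$ by a Morita equivalent algebra.

\subsection{Central sheaves}
Let $V\mapsto Z(V)$ be Gaitsgory's functor \cite{ga} from representations of $\Gv$ to perverse sheaves on $I\backslash L\G/I$. It is monoidal and central, convolution with $Z(V)$ is $t$-exact, and
\begin{equation}\label{zk}
Z(V)*K\cong K*\mathcal S_V\qquad(K\in\mathsf P),
\end{equation}
where $\mathcal S_V$ is the Satake sheaf, pure of weight zero. Let $N:Z(V)(1)\to Z(V)$ be the logarithm of monodromy.

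We need the following result of Bezrukavnikov \cite{be}. Let $d$ be a Duflo involution in a two-sided cell, and let $n\in\fgv$ lie in the nilpotent orbit that Lusztig \cite{lu} attaches to this cell. Modulo lower cells, the monoidal functor $V\mapsto Z(V)*IC_d$ is restriction to a subgroup of the centralizer of $n$, and $N$ becomes the action of $n$. Only the lowest cell has $n=0$.
\vskip .1in

Using $\ad:\fgv\to\fgv\otimes(\fgv)^*$ and the trace, define
\[\partial:\ Z(\fgv)(1)\longrightarrow Z(\fgv)*Z((\fgv)^*)(1)\xrightarrow{N*1}Z(\fgv)*Z((\fgv)^*)\longrightarrow\one.\]
The central structure of $Z$ extends the commutativity constraint. Hence contraction with $\partial$ defines a Koszul complex
\[\Kos=\big[\cdots\to Z(\Lambda^2\fgv)(2)\to Z(\fgv)(1)\to\one\big],\]
with $\one$ in degree zero. We regard it as an object of the equivariant derived category.

\begin{lemma}\label{kos}
There is $K\in\mathsf P$ such that, over $\overline{\mathbb F}_q$, the object $\Kos$ lies in the thick subcategory generated by the objects $K*K'^\vee$, $K'\in\mathsf P$.
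\end{lemma}

\begin{proof}
Exterior multiplication is a null-homotopy of $\partial*1:Z(\fgv)*\Kos\to\Kos$. By exactness, $\partial*1$ vanishes on every simple constituent $IC_w$ of the perverse cohomology of $\Kos$. It then vanishes on $IC_w*IC_{w^{-1}}$. This complex has a shift of $IC_d$ as a direct summand, for a Duflo involution $d$ in the cell of $w$. Modulo lower cells, $\partial*1$ on $IC_d$ is the linear form $x\mapsto\tr(\ad n\,\ad x)$. So $n=0$, and $w$ is in the lowest cell. That cell contains the longest element $w_0$ of the finite Weyl group, and $IC_{w_0}$ factors through the spherical level. Therefore $IC_w$ is, up to shift, a summand of some $K_w*K'^\vee$. Take $K=\bigoplus K_w$.
\end{proof}

From now on we fix $K$ as in Lemma \ref{kos}, large enough that $\cE_K$ generates.

\subsection{Shtukas}\label{sht}
In this subsection and in Section 3, $Y$ is any smooth projective geometrically connected curve over $\Fq$. Let $S$ be a finite set of places, $U=Y\setminus S$ and $\Sigma=S(\overline{\mathbb F}_q)$. Let $\Bun_S$ be the stack of $\G$-bundles with Borel reductions along $S$, and let $\cA_S$ be the space of finitely supported functions on $\Bun_S(\Fq)$. It is a module over $\cH_S=\bigotimes_{v\in S}\cH_v$ and over the spherical Hecke algebra $\TT$ of the places in $U$. For $g\in\Gv$, let $\fm_g\subset\TT$ be the maximal ideal with Satake parameters $(g^{d_u})_{u\in U}$.
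\vskip .1in

An equivariant complex $\cK$ on $(L\G/I)^\Sigma$ can be pulled back to the stack of modifications along $\Sigma$, and pushed with compact supports to $\Bun_S\times\Bun_S$. We call this kernel $\cK$ as well. Convolution becomes composition of kernels. Set
\[H^j(\cK)=H^j_c\big(\Bun_{S,\overline{\mathbb F}_q},(\mathrm{id},\Fr)^*\cK\big),\]
and similarly at other parahoric levels. By base change, this is the cohomology with compact supports of a Deligne--Mumford stack of shtukas with legs at $\Sigma$. The algebra $\TT$ acts on it, and $H^*(\one)=\cA_S$ in degree zero. If $\cK$ is defined over a finite field, a power of Frobenius acts locally finitely, and we write $H^j(\cK)_0$ for the part of weight zero. By Deligne's theorem, if $\cK$ has weights $\le w$ then $H^j(\cK)$ has weights $\le w+j$.

Let $\cK$ be a kernel defined over $\Fq$, possibly between two different levels. The group $H^*(\cK*\cK')$ is the cohomology with compact supports of $\cK(y,y')\otimes\cK'(y',\Fr\,y)$. The substitution $y_1=\Fr\,y$ gives the partial Frobenius isomorphism
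\[\rot_\cK:H^*(\cK*\cK')\xrightarrow{\ \sim\ }H^*(\cK'*\cK).\]
It commutes with $\TT$ and preserves weights. It is natural in $\cK'$, and in $\cK$ for morphisms fixed by Frobenius. Moreover $\rot_{\cK_1*\cK_2}=\rot_{\cK_2}\rot_{\cK_1}$.
\vskip .1in

For representations $(V_i)_{i\in J}$ of $\Gv$, let $\mathscr H^j$ be the $j$-th cohomology sheaf with compact supports, on $U^J$, of the stack of shtukas with moving legs, Iwahori level at $S$ and coefficients $\boxtimes\,\mathcal S_{V_i}$.

\begin{theorem}\label{xue}\
\begin{enumerate}
\item \cite{x1,x2} The sheaf $\mathscr H^j$ is ind-lisse. Its geometric generic stalk is finitely generated over $\TT$, and the partial Frobenius maps give it a continuous action of $\mathrm{Weil}(U)^J$ commuting with $\TT$.
\item \cite[Propositions 6.2, 7.1]{laf} The Hecke operator of $V$ at $u\in U$ is obtained by creating two legs $V,V^*$ at $u$, applying partial Frobenius $d_u$ times to the first, and annihilating them. The element $\Fr_u$ of the $i$-th factor $\mathrm{Weil}(U)$ is killed by the Hecke polynomial of $V_i$ at $u$.
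\item \cite{sal,ex} Nearby cycles commute with the direct image defining $\mathscr H^j$. In particular, for $J=\Sigma$, the canonical map from $H^j(\boxtimes_{x\in\Sigma}Z(V_x))$ to the generic stalk of $\mathscr H^j$ is an isomorphism.
\end{enumerate}
\end{theorem}

\subsection{The variety of parameters}
For $g\in\Gv$ write $\tilde g=(g,q^{1/2})$. Let $\cL\subset\Gv\times\fgv$ be the subscheme defined by $\tilde g\xi=\xi$, that is, $\Ad(g)\xi=q\xi$. It is the union, over nilpotent orbits $\cO$, of the smooth subvarieties $\cL_\cO=\{\xi\in\cO\}$. For $e\in\cO$ and $(g,e)\in\cL$ put
\[D_e(g)=\det\big(1-\tilde g\mid(\fgv/[\fgv,e])^*\big).\]

\begin{lemma}\label{ci}\
\begin{enumerate}
\item The conjugates of $q^{h/2}Z_e^c\times\{e\}$ are Zariski dense in $\cL_\cO$, and $D_e$ has no zero on $q^{h/2}Z_e^c$.
\item The scheme $\cL$ is a reduced complete intersection.
\item Suppose that a regular function on $\cL$ vanishes on $\cL_{\cO'}$ whenever $\cO'\neq\cO$ and $\overline{\cO'}\supset\cO$. Then its restriction to $\{\xi=e\}$ is divisible by $D_e$.
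\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in q^{h/2}Z_e^c$. On the Lie algebra of the unipotent radical of the centralizer of $e$, the eigenvalues of $g$ have absolute value $>1$. On $\fgv/[\fgv,e]\cong\ker\ad f$, those of $\tilde g$ have absolute value $<1$. This gives (1).

Each $\cL_\cO$ has dimension $n=\dim\Gv$, so the $n$ equations $r_i$ of $\cL$ form a regular sequence. Near a point $(g,e)$ choose equations $t_1,\dots,t_n$ for $\cL_\cO$ in $\Gv\times\fgv$, and write $r_i=\sum c_{ij}t_j$. Along $\cL_\cO$ the matrix $(c_{ij})$ is the differential of $(g,\xi)\mapsto\tilde g\xi-\xi$ on the normal space. It is block triangular. Variation of $g$ gives an isomorphism onto $[\fgv,e]$, and the other block is $\tilde g-1$ on $\fgv/[\fgv,e]$. So $\det(c_{ij})$ is a unit times $D_e$. By (1), $\cL$ is generically smooth, and (2) follows.

A function as in (3) is killed by every $t_j$ near $(g,e)$, because $\cL$ is reduced. Now use the linkage formula $(r):(t)=(r,\det(c_{ij}))$ for regular sequences \cite[Section 2.3]{bh}.
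\end{proof}

\section{Descent from Iwahori level}

Set $\bK=K^{\boxtimes\Sigma}$, which is defined over $\Fq$, and $\bC=\bK*\bK^\vee$. Fix a semisimple $s\in\Gv$ and write $\fm=\fm_s$. The sheaves $Z(V)$ are not pure. The next lemma says that at $\fm$ they obey Deligne's bound as if they were.

\begin{lemma}\label{wt}
The localization $H^j(\boxtimes_{x\in\Sigma}Z(V_x))_\fm$ has weights $\le j$.
\end{lemma}

\begin{proof}
By Theorem \ref{xue}(3), we may identify the group before localization with the generic stalk $H$ of $\mathscr H^j$. The power $\Fr^m$ used to define weights acts through an element of $\mathrm{Weil}(U)^\Sigma$ of degree $(m,\dots,m)$. The part of weight $>j$ is a finitely generated $\TT$-module and a direct summand. By Nakayama's lemma it is enough to bound the weights of the finite-dimensional space $H/\fm H$.

Consider the factor $\mathrm{Weil}(U)$ indexed by $x$. By Theorem \ref{xue}(2), every eigenvalue of $\Fr_u$ on $H/\fm H$ is $\lambda^{d_u}$ for an eigenvalue $\lambda$ of $s$ on $V_x$. Take an irreducible constituent, and twist it by a character of the degree so that it extends to $\pi_1(U)$. By Chebotarev's theorem, an element of the geometric fundamental group is a limit of Frobenius elements whose degrees tend to $0$ in $\widehat\Z$. So it acts unipotently. By Kolchin's theorem the geometric fundamental group acts trivially on the constituent.

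Thus all constituents of $H/\fm H$ are characters of $\Z^\Sigma$. The weights can therefore be computed with the element $(\Fr_u,\dots,\Fr_u)$, for any $u\in U$. Since $\mathscr H^j$ is ind-lisse, this element is the Frobenius on the stalk at $(u,\dots,u)$. There the coefficient sheaf is pure of weight zero, and Deligne's bound applies.
\end{proof}

\begin{theorem}\label{descent}
The following sequence is exact after localization at $\fm$:
\[0\longrightarrow\cA_S\xrightarrow{\ \eta\ }H^0(\bC)_0\xrightarrow{\ \eta*1-1*\eta\ }H^0(\bC*\bC)_0 .\]
\end{theorem}

\begin{proof}
We work over a finite field over which the points of $\Sigma$ are rational. Let $\bQ$ be the cone of $\eta$, with triangle
\[\bQ[-1]\xrightarrow{\ \theta\ }\one\xrightarrow{\ \eta\ }\bC\xrightarrow{\ p\ }\bQ .\]
The multiplication of $\bC$ splits $1*\eta$. By induction, $\bC*\bQ^{*n}$ is a direct summand of $\bC^{*(n+1)}$. For a mixed complex $P$ put
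\[h^j(P)=\big(H^j(P*\Kos^{\boxtimes\Sigma})_0\big)_\fm .\]

First, let $P$ be $\one$ or a summand of a positive power of $\bC$. We claim that
\begin{equation}\label{h0}
h^j(P)=0\ \text{ for }j<0,\qquad h^0(P)=\big(H^0(P)_0\big)_\fm .
\end{equation}
Indeed, $H^j(P*\boxtimes Z(V_x))_\fm$ has weights $\le j$. For $P=\one$ this is Lemma \ref{wt}. In the other cases the complex is pure of weight zero, by centrality and (\ref{zk}). Now the cone of $\one\to\Kos^{\boxtimes\Sigma}$ is an iterated extension of objects $\boxtimes Z(V_x)(k)[k]$ with $k\ge1$. Such an object contributes weights $\le j-k$ to $H^j$, hence nothing of weight zero in degrees $j\le0$. This proves (\ref{h0}).

Next, call an object $P$ over $\overline{\mathbb F}_q$ {\it nilpotent} if $\theta^{*r}*1_P=0$ for some $r$. Nilpotent objects form a thick subcategory, since the exponents add in a distinguished triangle. The map $\eta*1_\bK$ is split by the counit, so every object of the form $\bK*P'$ is nilpotent. By Lemma \ref{kos}, $\Kos^{\boxtimes\Sigma}$ is nilpotent. If $P$ is nilpotent, then so is $\bQ*P$, the cone of $P\to\bC*P$. Consequently, for each $n$ and all large $r$, the iterated connecting map
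\[h^{j-r}(\bQ^{*(n+r)})\longrightarrow h^j(\bQ^{*n})\]
is zero. For $j<0$ it is also surjective, because $h^i(\bC*\bQ^{*k})=0$ for all $i<0$ and $k\ge0$. Hence $h^j(\bQ^{*n})=0$ for $j<0$.

Taking $n=1,2$ and $j=-1$, we find that $h^0(\one)\to h^0(\bC)$ and $h^0(\bQ)\to h^0(\bC*\bQ)$ are injective. So $h^0(\one)$ is the kernel of
\[(1*p)(\eta*1):h^0(\bC)\longrightarrow h^0(\bC*\bQ).\]
As $(1*p)(1*\eta)=0$, this kernel contains that of $\eta*1-1*\eta$, which in turn contains $h^0(\one)$. The theorem now follows from (\ref{h0}).
\end{proof}

\section{The multiplicity formula}

\subsection{Automorphic functions as twisted traces}
From now on $Y=\PP^1$. Let $\sigma$ be the Frobenius permutation of $\Sigma$. It acts on tensor powers indexed by $\Sigma$. The following proposition is proved in the Appendix.

\begin{prop}\label{sph}
For $\cF_x\in\mathsf S$, $x\in\Sigma$, there is an isomorphism, natural in each $\cF_x$,
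\[H^0\big(\boxtimes_x\cF_x\big)\cong\Gamma\Big(\cL,\bigotimes_x\cF_x\Big)^{\Gt}.\]
At a point $(g,\xi)$, the algebra $\TT$ acts through $\TT/\fm_g$, and $\rot_{\cF^{\boxtimes\Sigma}}$ acts by applying $\tilde g\sigma$ to the factor $\cF^{\otimes\Sigma}$.
\end{prop}

If $\gamma$ is an automorphism of an algebra, a {\it $\gamma$-trace} is a linear form $\tau$ with $\tau(xy)=\tau(y\,\gamma(x))$. Such a form is fixed by $\gamma$. The basic example is the character $x\mapsto\tr(x\gamma)$ of a module with a compatible action of $\gamma$. Let $\bA=\sA^{\otimes\Sigma}$, the tensor product being over $\C[\fgv]$, and write $\sA_\xi$, $\bA_\xi$ for the fibres at $\xi$.

\begin{definition}
Let $\cT_S$ be the space of $\tau\in\Gamma(\cL,\bA^*)^{\Gv}$ such that $\tau_{g,\xi}$ is a $\tilde g\sigma$-trace on $\bA_\xi$ for all $(g,\xi)\in\cL$.
\end{definition}

Such a $\tau$ is fixed by $(1,q^{1/2})\sigma$, and hence by all of $\Gt$. Twisted traces are Morita invariant. So $\tau$ extends uniquely when $K$ is enlarged, and can be evaluated on the endomorphisms of any $\cE_{K'}$. For a generator $B$ and $v\in S$, let $\bB$ be the object equal to $B$ at the points over $v$ and to $\one$ elsewhere. It acts on $\cT_S$, pointwise on $\cL$, by $(\bB\tau)(x)=\tau(\bB*x)$.

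\begin{theorem}\label{traces}
The map $\rot_\bK\circ\,\eta$ is a $\TT$-linear map $\cA_S\to\cT_S$, which becomes bijective after localization at any $\fm_s$. The operator $\bB$ on $\cT_S$ corresponds to a nonzero multiple of $T_w+1\in\cH_v$ if $w$ is a simple reflection, and to translation by $w$ if $w$ has length zero.
\end{theorem}

\begin{proof}
Let $\bE=\bK^\vee*\bK$, with comultiplication $\mu=1*\eta*1$. Use $\rot_\bK$ to identify $H^0(\bC)$ with $H^0(\bE)$, and $H^0(\bC*\bC)$ with $H^0(\bE*\bE)$. By naturality, $1*\eta$ becomes $\mu$. Likewise $\eta*1$ becomes $\mu$ if we use $\rot_{\bK*\bE}=\rot_\bE\rot_\bK$ on its target. So the kernel in Theorem \ref{descent} is defined by $\rot_\bE\,\mu\tau=\mu\tau$. We have $\bE=\bA^*$, and $\mu$ is dual to multiplication. By Proposition \ref{sph}, this equation is the twisted trace condition. All of $H^0(\bE)$ has weight zero, since Frobenius acts on it as $\sigma$. The first assertion follows from Theorem \ref{descent}.

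Define an operator on $\cA_S$ by
\[T_\bB:\ H^0(\one)\longrightarrow H^0(\bB*\bB^\vee)\xrightarrow{\rot_\bB}H^0(\bB^\vee*\bB)\longrightarrow H^0(\one).\]
The map $x\mapsto\bB*x$ is dual to the counit $\bK^\vee*\bB^\vee*\bB*\bK\to\bK^\vee*\bK$. Since $\rot_{\bB*\bK}=\rot_\bK\rot_\bB$, naturality shows that our map intertwines $T_\bB$ with $\bB$. If $w$ has length zero, then $\bB$ is the graph of an automorphism of $\Bun_S$, and $T_\bB$ is the induced translation.

If $w$ is a simple reflection, $\bB$ is the composite of the graph of a projection $\Bun_S\to\Bun'$ and its transpose. Here $\Bun'$ has minimal parahoric level at $v$. For each of these two kernels, the two middle groups are the cohomology of a $\PP^1$-bundle over $\Bun'(\Fq)$, in which $\Bun_S(\Fq)$ is the set of $\mathbb F_{q_v}$-points. For one kernel, the outer maps are the cycle class map and integration along $\PP^1$. For the other, they are pullback and restriction to the points. So $T_\bB$ is a nonzero multiple of summation along the fibres followed by pullback. This is $T_w+1$.
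\end{proof}

\subsection{Traces on a fibre}
Let $a=(g,q_v^{1/2})$ fix $e$. Write $M(a,e)$ for the space of $a$-traces on $\sA_e$ that vanish on the radical. It is a sum of lines, one for each simple $\sA_e$-module fixed by $a$.

\begin{lemma}\label{fibre}
Assume that $a$ is semisimple.
\begin{enumerate}
\item We have $M(a,e)\cong K(a,e)$, compatibly with $\cH_v$ and with the centralizer of $(g,e)$.
\item If $g\in q_v^{h/2}Z_e^c$, then every $a$-trace on $\sA_e$ lies in $M(a,e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivalence $R\Hom(\cE_K,-)$ and d\'evissage identify $K^D(\cB_e)$ with the Grothendieck group of $D$-equivariant $\sA_e$-modules. Specialize at $a$. A nontrivial $D$-orbit of simple modules contributes zero, and a fixed simple module contributes a line. So taking characters gives a bijection $K(a,e)\to M(a,e)$. The operator $B$ sends the character of a complex to the character of its image under the adjoint of $\Xi_B$. That adjoint is $\Xi_B$ with shifted grading, or $\Xi_B^{-1}$ in length zero. This is the action of Subsection \ref{std}, and (1) follows.

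For (2), let $\mathcal U\subset\fgt$ be the preimage of the Slodowy slice $e+\ker\ad f$. It is smooth. The bundle $\cE_K|_{\mathcal U}$ is a tilting generator, and its endomorphism algebra maps onto $\sA_e$. So the dimension of the space of $a$-traces on $\sA_e$ is at most that of the twisted Hochschild homology group
\[H^0\big(\mathcal U\times\mathcal U,\ \mathscr O_\Delta\otimes^L\mathscr O_{\mathrm{graph}(a)}\big).\]
The only fixed point of $a$ on the slice is $e$, so $\mathcal U^a=\cB_e^g$ is smooth and projective. As $a$ is semisimple, the $p$-th Tor sheaf is $\Omega^p_{\mathcal U^a}$. The dimension is therefore at most
\[\sum_p\dim H^p(\cB_e^g,\Omega^p)\le\dim H_*(\cB_e^g)=\dim M(a,e).\qedhere\]
\end{proof}

In a $\tilde g\sigma$-trace on $\bA_e$, the trace identity lets us move an entry from one tensor factor to the next factor of its $\sigma$-orbit. Restricting to one factor over each place thus identifies these traces with the tensor product, over $v\in S$, of the spaces of $\tilde g^{d_v}$-traces on $\sA_e$. This commutes with the operators $\bB$ and with passage to semisimple quotients. Hence the $\tilde g\sigma$-traces on the semisimple quotient $\overline{\bA}_e$ form a $Z_e$-equivariant vector bundle $\cV_e$ on $q^{h/2}Z_e$, with fibres
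\begin{equation}\label{ve}
\cV_{e,g}=\bigotimes_{v\in S}M(\tilde g^{d_v},e).
\end{equation}
We set $\cT_e=\Gamma(q^{h/2}Z_e,\cV_e)^{Z_e}$.

\subsection{The filtration by nilpotent orbits}
Number the nilpotent orbits $\cO_1,\cO_2,\dots$ by increasing dimension. Let $\cT_{\le i}\subset\cT_S$ consist of the $\tau$ that vanish on $\cL_{\cO_j}$ for all $j>i$.

\begin{prop}\label{filt}
For $e\in\cO_i$, the map $\tau\mapsto\big(g\mapsto\tau_{g,e}/D_e(g)\big)$ is an isomorphism of $\TT\otimes\cH_S$-modules $\cT_{\le i}/\cT_{\le i-1}\cong\cT_e$.
\end{prop}

\begin{proof}
The quotient by $D_e$ is regular, by Lemma \ref{ci}(3). It vanishes on the radical for $g\in q^{h/2}Z_e^c$, by Lemma \ref{fibre}(2), and hence for all $g$. So the map is well defined. It is injective by Lemma \ref{ci}(1).

For surjectivity, let $\Gamma=Z_e\times\C^\times\times\langle\sigma\rangle$, where $\C^\times$ embeds in $\Gt$ by $z\mapsto(z^h,z)$. This reductive group acts on $\overline{\bA}_e$, and the twisted traces form an equivariant vector bundle on $\Gamma$. An element of $\cT_e$ is a $Z_e$-invariant section over $Z_e\times\{(q^{1/2},\sigma)\}$. Being a family of twisted traces, it is also fixed by $(q^{1/2},\sigma)$, and so by $\Gamma$. It therefore extends to an invariant section over $\Gamma$. Such sections are the cocommutative elements of the cosemisimple coalgebra $\C[\Gamma]\otimes\overline{\bA}_e^{\,*}$, whose comodules are the equivariant $\overline{\bA}_e$-modules. Hence $\cT_e$ is spanned by the characters $\chi_P$ of $\Gamma$-equivariant $\overline{\bA}_e$-modules $P$.

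Fix such a $P$. The unipotent radical of the stabilizer of $e$ acts on each matrix factor of $\overline{\bA}_e$, and this action lifts uniquely to the simple module. So $P$ is equivariant for the whole stabilizer of $e$ in $\Gt\times\langle\sigma\rangle$, and defines an equivariant $\bA$-module on $\cO_i$. Extend it to a coherent equivariant $\bA$-module supported on $\overline{\cO_i}$. Since $\bA$ is free of finite rank over $\C[\fgv]$, the extension has a finite resolution $P_\bullet$ by equivariant $\bA$-modules that are finite projective over $\C[\fgv]$. Set
\[\tau_{g,\xi}(x)=\sum_k(-1)^k\tr\big(x\,\tilde g\sigma\mid P_{k,\xi}\big).\]
This is an element of $\cT_{\le i}$. The homology of the fibre of $P_\bullet$ at $e$ is $P\otimes\Lambda^\bullet(\fgv/[\fgv,e])^*$. Therefore $\tau_{g,e}=D_e(g)\chi_P(g)$.
\end{proof}

\begin{lemma}\label{quot}
Let $u\in S$ and $\fm=\fm_s$. Every simple $\cH_u$-quotient of $\cT_e/\fm\cT_e$ has the form $AZ(X(g,e,\rho))$ for some $g$ and $\rho$.
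\end{lemma}

\begin{proof}
The ring of $Z_e$-invariant functions on $q^{h/2}Z_e$ is finite over $\TT$. So finitely many closed $Z_e$-orbits lie over $\fm$. Let $\mathcal I$ be the ideal of their union, and filter $\cT_e$ by the submodules $\Gamma(\mathcal I^k\cV_e)^{Z_e}$. By finite generation of invariants, applied to the Rees module, these lie in $\fm\cT_e$ for large $k$. The graded pieces are sums of spaces
\[\big(\mathrm{Sym}^k(N_g^*)\otimes\cV_{e,g}\big)^{Z_e(g)},\]
where $g$ is semisimple, $Z_e(g)$ is its centralizer in $Z_e$, and $N_g$ is the normal space to its orbit. By (\ref{ve}) and Lemma \ref{fibre}(1), each is a direct summand of a sum of copies of $K(\tilde g^{d_u},e)$. A simple quotient of a finitely filtered module is a quotient of one of its graded pieces. Now apply (K1).
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pf}
We begin with (1). The element $s_0\in A_\psi$ has finite order. Choose a place $u$ with $s_0^{d_u}=s_0$ at which $\pi_u$ is spherical with Satake parameter $s_u$. By (K2), $\pi_u=\pi_u(1)$ is the Aubert--Zelevinsky dual of a square integrable representation. Let $S$ contain $u$ and all places where $\pi_v\not\cong\pi_v(1)$. Put $\fm=\fm_s$, and let $\pi_S=\bigotimes_{v\in S}\pi_v$, regarded as an $\cH_S$-module. We claim that
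\begin{equation}\label{mult}
m(\pi)=\dim\Hom_{\cH_S}(\cA_S/\fm\cA_S,\pi_S).
\end{equation}
By duality, the right side counts Hecke-equivariant maps from the fixed vectors of the contragredient $\check\pi$ to the space of all functions on $\Bun_S(\Fq)$. A function in the image generates a $\check\pi_u$-isotypic representation of $\G(F_u)$, so it is an automorphic form. The real parts of its exponents are among those of the Jacquet modules of $\check\pi_u$. These are strictly negative, by Casselman's criterion for $AZ(\check\pi_u)$. So the form is square integrable \cite[I.4.11]{mw}. The discrete spectrum is semisimple, and $m(\check\pi)=m(\pi)$ by complex conjugation. This proves (\ref{mult}).
\vskip .1in

By Theorem \ref{traces} we may replace $\cA_S$ in (\ref{mult}) by $(\cT_S)_\fm$, which is filtered by the modules $(\cT_{e'})_\fm$. The curve $U$ has points of every large degree. Hence $\fm_g=\fm$ only if the semisimple part of $g$ is conjugate to $s$. The centralizer of $s$ has finitely many orbits on the $q$-eigenspace of $\Ad(s)$. The orbit of $e$ is dense, and the others lie in strictly smaller nilpotent orbits. So the top piece of the filtration is $(\cT_e)_\fm$, and it is supported on the $Z_e$-conjugacy class of $s$. This class is open and closed in $q^{h/2}Z_e$, because $s$ is semisimple with finite stabilizer $A_\psi$. Using (\ref{ve}), Lemma \ref{fibre} and (K2), we obtain
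\begin{equation}\label{top}
(\cT_e)_\fm=(\cV_{e,s})^{A_\psi}=\bigoplus_{(\rho_v)}\Big(\bigotimes_{v\in S}\rho_v\Big)^{A_\psi}\otimes\bigotimes_{v\in S}\pi_v(\rho_v).
\end{equation}
For $e'$ not conjugate to $e$, Lemma \ref{quot} and (K1) show that $\cT_{e'}/\fm\cT_{e'}$ has no nonzero map to $\pi_u$. So every homomorphism counted in (\ref{mult}) factors through (\ref{top}). This proves (1).
\vskip .1in

For (2), take $S$ large and a nonzero cusp form in $\pi$ of level $S$. It has finite support and is killed by $\fm_s$. By Theorem \ref{traces}, its image in $\cT_S$ is nonzero. By Proposition \ref{filt}, some $\cV_e$ has a nonzero section killed by $\fm_s$. Then the semisimple part of $g$ is conjugate to $s$ on a whole connected component of $q^{h/2}Z_e$. Choose $s_0\in Z_e^c$ with $s_0q^{h/2}$ in that component. The centralizer of $s_0$ in $Z_e$ is reductive and contains no nontrivial torus. It is therefore finite, and $(s_0,e,h,f)$ is a discrete parameter. \qed

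\section{Multiplicities for $F_4$-split}

Let $\G=F_4$, let $e$ be of type $F_4(a_3)$, and take $s_0=1$. Then $A_\psi=A_{\psi_v}=S_4$. In the numbering of \cite{cmbo} and \cite{bl}, the basic Arthur packet is
\[\Pi^{mic}_{\mathcal S_0}=\{X_{20},X_{19},X_{17},X_{13},X_5\},\]
with labels $(4)$, $(31)$, $(22)$, $(211)$, $(1^4)$. The first four members are Iwahori-spherical, so they make sense over $F_v$. The character table of $S_4$ gives the following.

\begin{corollary}\label{f4}
Let $\pi_v$ be $X_{19}$ at $a$ places, $X_{17}$ at $b$ places, $X_{13}$ at $c$ places, and $X_{20}$ elsewhere. With the convention $0^0=1$,
\[m(\pi)=\frac1{24}\Big(2^b\big(3^{a+c}+3(-1)^{a+c}\big)+6\cdot0^b\big((-1)^a+(-1)^c\big)+8\cdot0^{a+c}(-1)^b\Big).\]
The other members $X_7,X_8,X_9,X_{11},X_{15},X_{18}$ of the weak Arthur packet do not occur in any discrete automorphic representation that is Iwahori-spherical everywhere and equal to $X_{20}$ almost everywhere.
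\end{corollary}

Eisenstein series account for only a small part of these multiplicities.

\begin{corollary}
For $b=c=0$, the multiplicity of $\pi$ in the space of cusp forms is $3^a/24+O(2^a)$.
\end{corollary}

\begin{proof}
Keep the notation of Subsection \ref{pf}. Let $R=\C[\Gv]^{\Gv}$, and let $\cT'$ be the kernel of $(\cT_S)_\fm\to(\cT_e)_\fm$. There is an exact sequence
\[\Hom_R(\C_s,(\cT_S)_\fm)\longrightarrow(\cT_e)_\fm\longrightarrow\Ext^1_R(\C_s,\cT').\]
The first term consists of finitely supported Hecke eigenfunctions, which are cusp forms. So it is enough to show that $\pi_S$ occurs $O(2^a)$ times in each $\Ext^1_R(\C_s,\cT_{e'})$ with $e'$ not conjugate to $e$.

This group is $\Gamma(\cV_{e'}\otimes\mathcal G)^{Z_{e'}}$, for a coherent sheaf $\mathcal G$ supported over $s$ and independent of $S$. Filter it as in Lemma \ref{quot}. The identity component of $Z_{e'}(g)$ acts trivially on $\cV_{e',g}$. Its invariants in $\mathrm{gr}\,\mathcal G$ at $g$ have finite dimension, since $\mathrm{gr}\,\mathcal G$ is supported on the null cone of $N_g$. So the number in question is at most a constant times the multiplicity of $\pi_S$ in a fibre (\ref{ve}).

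By \cite[Theorem 8.6.23]{cg}, the multiplicity of $\pi_v(\rho)$ in $K(\tilde s^{d_v},e')$ is the total dimension of the stalk at $e'$ of $IC(\rho)$ on $\fgv(2)$. This is $1$ for $\rho=(4)$. The space $\fgv(2)\cong\C^2\otimes\mathrm{Sym}^2\C^3$ consists of pairs of plane conics, and $S_4$ permutes the four common points of a generic pair. By the decomposition theorem, $IC(4)\oplus IC(31)$ is a summand of the direct image from the smooth variety of pairs with a marked common point. Outside the open orbit, the common zero locus has total Betti number at most $3$. So the stalks of $IC(31)$ there have dimension at most $2$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{sph}}

We first place all legs at $0\in\PP^1(\Fq)$. The description of sheaves on $\Bun=\Bun_\emptyset$ that we use goes back to \cite{laf1}. The argument is a direct version, in genus zero, of the trace computation of \cite{agkrrv}.

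Write $\cK_\cF$ for the kernel on $\Bun\times\Bun$ attached to $\cF\in\mathsf S$. Let $\delta$ be the extension by zero of the constant sheaf on the open substack $B\G$ of trivial bundles. Set
\[[\cF_1,\cF_2]=\cK_{\cF_1}*(\delta\boxtimes\delta)*\cK_{\cF_2},\qquad O=H^*(B\G)=\C[\fgv]^{\Gv}.\]
The functor $H^*$ and the maps $\rot$ are defined for arbitrary kernels.

\begin{lemma}\label{a1}\
\begin{enumerate}
\item The functor $\cF\mapsto\cK_\cF*\delta$ is fully faithful on $\Hom^*$.
\item Up to a fixed shift, $\Hom^*([\cF_1,\cF_2],\cK_\cF)=\Hom^*(\cF_1*\cF_2,\cF)$.
\item The map $\rot_{\cF_1}$ identifies $H^*([\cF_1,\cF_2])$ with $\Hom^*(\one,\cF_2*\cF_1)\otimes_OH_c^*(B\G)$.
\item The thick subcategory generated by the $[\cF_1,\cF_2]$ contains every bounded constructible complex extended by zero from a quasi-compact open substack.
\end{enumerate}
\end{lemma}

\begin{proof}
Modifications at $0$ between trivial bundles form the stack $\G\backslash\G[t^{-1}]/\G$, and $\G[t^{-1}]/\G$ is the big cell of the affine Grassmannian. Loop rotation contracts $\G[t^{-1}]$ onto $\G$. By the contraction principle, the restriction of $\cK_\cF$ to $B\G\times B\G$ is $\Delta_!\,i^!\cF$, where $i$ is the inclusion of the base point. The module $H^*(B\G,i^!\cF)=\Hom^*(\one,\cF)$ is free over $O$, so $i^!\cF$ is a sum of shifted constant sheaves. Also $H^*(B\G\times B\G,\Delta_!\C)$ is a shift of $\Ext_{O\otimes O}(O,O\otimes O)$, which is free of rank one over $O$. Together with the adjunctions between $\cF$ and $\cF^\vee$, these facts give (1), (2) and (3).

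The points of $\Bun$ are the bundles $\mathcal P_\lambda$, for $\lambda$ a dominant coweight, and their automorphism groups are connected. For $\cF=IC_\lambda$, the stalk of $\cK_\cF*\delta$ at $\mathcal P_\mu$ vanishes unless $\mu\le\lambda$. The Schubert variety of $\lambda$ meets the $\G[t^{-1}]$-orbit of $t^\lambda$ in $\G t^\lambda=\G/P_\lambda$. So the stalk at $\mathcal P_\lambda$ is the cohomology with compact supports of the affine space $\mathrm{Aut}(\mathcal P_\lambda)/P_\lambda$, and has rank one. By induction on $\lambda$, the objects $\cK_\cF*\delta$ generate the extension by zero of the constant sheaf on each stratum. Taking external products gives (4).
\end{proof}

\begin{lemma}\label{a2}
For $\cF\in\mathsf S$ there is a natural graded isomorphism $H^*(\cK_\cF)\cong\Gamma(\cL,\cF)^{\Gv}$. Under it, $\rot_{\cF'}:H^*(\cK_{\cF'*\cF})\to H^*(\cK_{\cF*\cF'})$ is the action of $\tilde g$ on $\cF'$.
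\end{lemma}

\begin{proof}
Let $\mathsf R$ be the graded category formed by the $[\cF_1,\cF_2]$. By Lemma \ref{a1}(1) and Theorem \ref{coh}(1), left or right $\mathsf R$-modules are graded quasi-coherent sheaves on $(\fgv/\Gv)^2$. In particular $\mathsf R$ has finite global dimension. Resolving a kernel $\cK$ by objects of $\mathsf R$ gives a natural spectral sequence
\[\Tor_p^{\mathsf R}\big(H^*|_{\mathsf R},\ \Hom^*(-,\cK)\big)\Longrightarrow H^*(\cK).\]
It exists for the kernels in Lemma \ref{a1}(4). It also exists for $\cK_\cF$, which is the colimit of its truncations to quasi-compact open substacks, since both sides commute with this colimit.

By Lemma \ref{a1}(2), the module $\Hom^*(-,\cK_\cF)$ is the direct image of $\cF$ under the diagonal of $\fgv/\Gv$. Frobenius acts on morphisms of degree $2n$ by $q^n$. So, by Lemma \ref{a1}(3), $H^*|_{\mathsf R}$ is the direct image of $\C[\fgv]\otimes_OH^*_c(B\G)$ under the graph of multiplication by $q$. The fibre product of the diagonal and this graph is $\cL/\Gv$, and the two maps are Tor-independent by Lemma \ref{ci}(2). The second page is therefore
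\[\Tor_p^O\big(\Gamma(\cL,\cF)^{\Gv},\ H^*_c(B\G)\big).\]
The augmentation ideal of $O$ vanishes on $\cL$, because $\cL$ is reduced and $\xi$ is nilpotent on it. The module $H_c^*(B\G)$ is a shift of the graded dual of $O$. So the only nonzero column is $p=\operatorname{rank}\G$, and it is $\Gamma(\cL,\cF)^{\Gv}$ up to a shift independent of $\cF$. Taking $\cF=\one$ shows that the total shift is zero.

The map $\rot_{\cF'}$ is defined for every kernel, so it acts on the spectral sequence. Convolving a kernel with $\cF'$ on the left or on the right tensors its module with $\mathrm{pr}_1^*\cF'$ or $\mathrm{pr}_2^*\cF'$. By the construction in Lemma \ref{a1}(2), the equality $\cK_{\cF'}*\cK_\one=\cK_\one*\cK_{\cF'}$ induces the identification of these two bundles along the diagonal. By the construction in Lemma \ref{a1}(3), $\rot_{\cF'}$ induces their identification along the graph. At a point $(g,\xi)$ of the fibre product, the two identifications differ by $\tilde g$.
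\end{proof}

\begin{proof}[Proof of Proposition \ref{sph}]
By Theorem \ref{xue}(1), the cohomology sheaves of unramified shtukas are ind-lisse on $(\PP^1)^J$, hence geometrically constant. So the stalk at any tuple of points is canonically identified with the stalk at $(0,\dots,0)$. By fusion, the latter is the group in Lemma \ref{a2} for $\cF=\bigotimes\cF_x$. Its part of degree zero is the space of $\Gt$-invariants.

This identification respects morphisms of $\Gv$-modules, permutations of legs and partial Frobenius maps. No signs occur, as the complexes are even. The remaining morphisms of $\mathsf S$ are generated by the tautological map $\one\to\mathcal S_{\fgv}[2](1)$. By parity, this map lifts to one that is equivariant for changes of the local coordinate. It therefore extends to a leg moving on the curve, and induces a morphism of constant sheaves. So the identification is natural in each $\cF_x$.

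The map $\rot_{\cF^{\boxtimes\Sigma}}$ is the partial Frobenius on the legs carrying $\cF$, followed by their relabelling by $\sigma$. By Lemma \ref{a2}, it is $\tilde g\sigma$. Finally, by Theorem \ref{xue}(2), the Hecke operator of $V$ at $u$ acts by the function $\tr(g^{d_u}\mid V)$.
\end{proof}

\end{document}
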